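\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Spec}{{\rm Spec}}
\newcommand{\Spf}{{\rm Spf}}
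\newcommand{\Fil}{{\rm Fil}}
\newcommand{\syn}{{\rm syn}}
\newcommand{\an}{{\rm an}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Continuous $K$-theory via analytic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Algebraic cycles, affinoid algebras, continuous $K$-theory,
motivic cohomology}
\subjclass[2020]{Primary 14C25; Secondary 14G22, 19E08, 19E15}
\maketitle

\begin{quote}\emph{Abstract.}
Let $A$ be a regular affinoid algebra over a complete non-archimedean field
of any characteristic. We form Bloch's cycle complex out of the rigid analytic
subvarieties of the simplices of a given radius over $A$. We show that its
homology is the $E_2$-term of a spectral sequence converging to analytic
$K$-theory. As the radius grows, the sheafified complexes recover the motivic
cohomology of the infinitesimal thickenings in a smooth formal model, in all
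weights and degrees. The resulting cycle groups are the Galois cohomology
groups for a $p$-adic field, and they contain the big de Rham-Witt forms for a
field of Laurent series. We also relate the cycles of a single radius to the
$K$-groups of rings such as $\Z/p^m$.
\end{quote}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:Intro}
The higher Chow groups of Bloch \cite{Bloch} describe the $K$-theory of a
smooth variety through a spectral sequence (see \cite{FS} and \cite{Levine-HC}),
but they do not see nilpotent elements. Bloch and Esnault \cite{BE} began the
search for cycles which do. The basic test case is the tower of thickenings
$X_m = \fX \otimes O/\pi^m$ of a smooth formal scheme $\fX$ over a complete
discrete valuation ring $O$ with uniformizer $\pi$.

When $O = k[[t]]$ and the family is constant and semi-local, Gupta and Krishna
\cite{GK-0}, \cite{GK} identified the relative $K$-groups of this tower with
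groups of relative 0-cycles, as pro-abelian groups. This is possible because
those pro-groups are generated by symbols. In mixed characteristic they are
not, already for the tower $\{\Z/p^m\}$. A general answer must therefore
involve cycles of all dimensions, and it should take the form of a spectral
sequence. Elmanto-Morrow \cite{EM} and Bouis \cite{Bouis} have since
constructed motivic complexes $\Z(q)$ for arbitrary schemes by trace methods.
These tell us what the cycles ought to compute.

We shall show that Bloch's own definition gives such an answer, in all
characteristics, once algebraic subvarieties are replaced by rigid analytic
ones. No modulus condition and no extra equivalence relation is needed.

Let $F$ be a complete non-archimedean field and fix $\pi \in F$ with
$0 < |\pi| < 1$. For a regular affinoid $F$-algebra $A$ and $m \ge 0$, we set
\begin{equation}\label{eqn:simplex}
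A\langle \Delta^n \rangle_m =
A\langle x_0, \ldots , x_n\rangle/(x_0 + \cdots + x_n - \pi^m).
\end{equation}
In the coordinates $t_i = x_i/\pi^m$, this is the ring of analytic functions
on the part $|t_i| \le |\pi|^{-m}$ of the usual $n$-simplex over $A$. Let
$z^q(A,n;m)$ be the free abelian group on its integral closed subschemes of
codimension $q$ which meet all faces properly. Let $\CH^q(A,n;m)$ be the $n$-th
homology of $z^q(A, \bullet;m)$. Restriction to smaller simplices makes these
groups into a pro-abelian group indexed by $m$. We also let $K_n(A;m)$ be the
$n$-th homotopy group of the realization of
$K(A\langle \Delta^\bullet \rangle_m)$. The pro-group $\{K_n(A;m)\}_m$ is the
connective analytic $K$-group of Kerz, Saito and Tamme \cite{KST}.

When $F$ is discretely valued, we take $\pi$ to be a uniformizer, and we write
$O$ for the ring of integers and $k$ for the residue field. If $\sA$ is a formal
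model of $A$, the continuous $K$-theory $K^{\rm cont}(A)$ is the push-out of
$K(A) \leftarrow K(\sA) \to \{K(\sA/\pi^m)\}_m$.

\begin{thm}\label{thm:Main-0}
Let $A$ be a regular affinoid algebra over a complete non-archimedean field $F$.
For every $m \ge 0$, there is a strongly convergent spectral sequence
\[
E_2^{i,j} = \CH^{-j}(A, -i-j; m) \Longrightarrow K_{-i-j}(A;m).
\]
It has the following properties.
\begin{enumerate}
\item
It is compatible with the change of $m$ and with flat maps in $A$.
\item
It degenerates rationally, and
$K_n(A;m)_\Q \cong \bigoplus_q \CH^q(A,n;m)_\Q$.
\item
If $F$ is discretely valued and $A$ has a regular affine formal model, then
$\{K_n(A;m)\}_m \cong K^{\rm cont}_n(A)$ for all $n \ge 0$.
\end{enumerate}
\end{thm}

The spectral sequence is the new part. The identification of analytic with
continuous $K$-theory is due to \cite{KST}, under a weaker hypothesis on
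resolution of singularities. We shall prove the case stated in (3) along the way.

We next identify the $E_2$-terms. Let $\fX$ be a quasi-compact smooth formal
$O$-scheme. Let $\Z(q)^{\an}_m$ be the Zariski sheafification on $\fX$ of
$\Spf(\sA) \mapsto z^q(\sA[1/\pi], \bullet; m)[-2q]$.

\begin{thm}\label{thm:Main-1}
Let $O$ be a complete discrete valuation ring of equal or mixed characteristic.
For every $q \ge 0$, there is a long exact sequence of pro-abelian groups
\[
\cdots \to \{H^i(X_m, \Z(q))\}_m \to \{H^i(\fX, \Z(q)^{\an}_m)\}_m
\xrightarrow{\partial} H^{i-1}(X_1, \Z(q-1)) \to \cdots .
\]
\end{thm}

The third term is an ordinary higher Chow group of the special fiber. Thus the
motivic cohomology of the tower $\{X_m\}$ is the fiber of a residue map between
two cycle theories. For $\fX = \Spf(O)$, no sheafification is involved and we can
compute the cycle groups completely.

\begin{cor}\label{cor:Fields}
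Let $n \ge 0$ be an integer.
\begin{enumerate}
\item
If $F$ is a finite extension of $\Q_p$ and $q \ge 2$, then
\[
\{\CH^q(F,n;m)\}_m \cong \{H^{2q-n}(F, \mu_N^{\otimes q})\}_N,
\]
where the integers $N \ge 1$ are ordered by divisibility.
\item
If $F = k((t))$ with ${\rm char}(k) = p > 0$ and $q \ge 1$, then
\[
\{\CH^q(F,n;m)\}_m \cong \CH^q(k,n) \oplus \CH^{q-1}(k,n-1) \oplus
\begin{cases} \{\W_m\Omega^{n-1}_k\}_m & \text{if } q = n, \\
0 & \text{if } q \neq n. \end{cases}
\]
\end{enumerate}
\end{cor}

There is also a statement without pro-groups. We define $\CH^q(F,n;m)^\circ$ in
the same way as $\CH^q(F,n;m)$, but using the ring
$O[[x_0, \ldots , x_n]][1/\pi]/(\sum x_i - \pi^m)$ of bounded functions on the
open simplex.

\begin{thm}\label{thm:Finite}
Assume that $k$ is finite, and let $q \ge 2$ and $m \ge 1$. Then
$\CH^q(F,n;m)^\circ = 0$ unless $n \in \{2q-1, 2q-2\}$, and there is an exact
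sequence
\begin{multline*}
0 \to K_{2q-1}(O/\pi^m) \to \CH^q(F,2q-1;m)^\circ \to \W_{q-1}(k) \\
\to K_{2q-2}(O/\pi^m) \to \CH^q(F,2q-2;m)^\circ \to K_{2q-3}(k) \to 0.
\end{multline*}
\end{thm}

All of these results rest on one theorem, which involves no analysis. Let $k_0$
be a prime field and let $\Delta^\bullet$ be the standard cosimplicial scheme
over $k_0$. We call a cosimplicial scheme $Y^\bullet$ over $\Delta^\bullet$
\emph{admissible} if each $Y^n$ is affine, Noetherian and regular, and if the
maps $Y^n \to \Delta^n$ and the degeneracy maps $Y^{n+1} \to Y^n$ are flat.
Bloch's definition yields a complex $z^q(Y^\bullet)$ (see \S~\ref{sec:CCM}).

\begin{thm}\label{thm:Main-2}
For every admissible $Y^\bullet$ and every $q \ge 0$, the cycle class map
\[
cyc \colon z^q(Y^\bullet) \to |\Z(q)(Y^\bullet)|[2q]
\]
to the realization of the level-wise motivic complexes is a quasi-isomorphism.
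\end{thm}

For $Y^\bullet = X \times \Delta^\bullet$ with $X$ smooth, this is the comparison
theorem of Voevodsky \cite{Voev} in the form given by Levine \cite{Levine-HC}.
We use that case as an input. The difficulty in general is that the schemes
$Y^n$ are not of finite type. They are limits of smooth varieties, but the maps
to these varieties are not flat, so cycles can not simply be pulled back.

Several earlier works are close to ours. Simplices whose coordinates do not add
up to a unit go back to \cite{BE}. Cycles over $k[[t]]$, and on formal and rigid
cubes, were used by Park-\"Unver \cite{PU} and Park \cite{Park-1}. After imposing
a congruence relation modulo $t^m$, they obtained the Milnor $K$-groups of
$k[t]/(t^m)$. Park \cite{Park-2} has proposed a theory for all schemes of finite
type along these lines. Homotopies of radius one underlie the rigid motives of
Ayoub \cite{Ayoub}. On the algebraic side, de Rham-Witt forms were described by
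0-cycles in \cite{Rulling}, and Iwasa-Kai \cite{IK} constructed Chern classes from
relative $K$-theory to the cycle complexes with modulus of Binda-Saito \cite{BS}.

We note two limits of the present paper. We prove nothing about the complexes of
\cite{BS} themselves. We also do not prove that the sheafification in
Theorem~\ref{thm:Main-1} can be omitted when $\fX$ is affine of positive relative
dimension.

\subsection{Outline of the proofs}\label{sec:Outline}
In \S~\ref{sec:Prelim}, we define $cyc$ by viewing a cycle as a motivic cohomology
class with support. The cone of $cyc$ is then the motivic cohomology of the
complements of all supports in good position. Unlike cycles, this cohomology can
be pulled back along any map.

In \S~\ref{sec:Moving}, we prove a moving lemma which puts the cycles on a smooth
affine variety in good position with respect to maps from arbitrary Noetherian
schemes. In \S~\ref{sec:Comparison}, we combine it with Popescu's theorem to show
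that the cone for the bicosimplicial scheme $Y^\bullet \times \Delta^\bullet$ is
acyclic. The graph of $Y^\bullet \to \Delta^\bullet$ makes the cone for
$Y^\bullet$ a retract of it. This proves Theorem~\ref{thm:Main-2}, and the
spectral sequence follows.

In \S~\ref{sec:Thick}, we use the fact that the integral models of the simplices
\eqref{eqn:simplex} resolve $\sA/\pi^m$. This reduces Theorem~\ref{thm:Main-1} to
known properties of $\Z(q)$. The computations for fields are made in
\S~\ref{sec:Fields}.

\section{Cycles as classes with support}\label{sec:Prelim}
This section lists the results on motivic complexes that we take from the
literature and constructs the map of Theorem~\ref{thm:Main-2}.

\subsection{Notations}\label{sec:Notn}
Products of schemes are taken over $k_0$. Regular rings are Noetherian by
convention. The codimension of a point of a Noetherian scheme is the dimension of
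its local ring. A subset has codimension $\ge q$ if all of its points do. This
property is preserved by inverse images under flat maps and by images under
finite flat maps.

If $W \subset Y$ is closed of codimension $\ge q$, then $Z^q_W(Y)$ is the group of
codimension $q$ cycles supported on $W$. Let $g \colon Y' \to Y$ be a map of
regular schemes such that $g^{-1}(W)$ also has codimension $\ge q$. Serre's
Tor-formula then defines $g^* \colon Z^q_W(Y) \to Z^q_{g^{-1}(W)}(Y')$. These maps
are compatible with composition (see \cite{GS}).

We write $|M_\bullet|$ for the realization of a simplicial spectrum or complex.
For complexes, this is the total complex formed with direct sums. A commutative
square of spectra or complexes is called cocartesian if it is a homotopy push-out.

\subsection{The motivic complexes}\label{sec:Motivic}
We let $\Z(q)$ be the motivic complex of \cite{EM} and \cite{Bouis}, and
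$\Z_p(q)^{\syn}$ the syntomic complex of \cite{BMS} and \cite{AMMN}. We use the
following facts.

\begin{enumerate}
\item[(M1)]
$\Z(q)$ is a Zariski sheaf which commutes with filtered colimits of rings. On
smooth schemes over a field, it is the classical motivic complex. There is a
functorial filtration $\Fil^q K$ of $K$-theory with graded pieces $\Z(q)[2q]$,
which splits naturally after tensoring with $\Q$. For a Noetherian ring $B$ of
finite dimension, the filtration is complete and $H^i(B, \Z(q)) = 0$ for
$i > q + \dim(B)$. See \cite{EM}, \cite{Bouis} and \cite{Bouis-2}.
\item[(M2)]
Let $P$ be a filtered colimit of smooth $O$-algebras. There is a natural fiber
sequence
\[
\Z(q)(P) \to \Z(q)(P[1/\pi]) \to \Z(q-1)(P/\pi)[-1].
\]
If $P$ is local, then $\Z(q)(P)$ lies in degrees $\le q$. See \cite{Levine-Loc},
\cite{Geisser} and \cite{Spitzweck} for the classical theory, and \cite{BK} for
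its agreement with $\Z(q)$ in mixed characteristic.
\item[(M3)]
Connective $K$-theory is left Kan extended from smooth $\Z$-algebras
\cite[Appendix~A]{EHKSY}. On local rings, $\tau^{\le q}\Z(q)$ agrees with the
left Kan extension of $\Z(q)$ from smooth $\Z$-algebras. See \cite{EM} and
\cite{Bouis-2}.
\item[(M4)]
Let $I \subset B$ be a nilpotent ideal. The fiber of $\Z(q)(B) \to \Z(q)(B/I)$
agrees with the corresponding fiber for $\Z_p(q)^{\syn}$ if $p$ is nilpotent in
$B$, and its cohomology is then $p$-power torsion. It agrees with the fiber for
$L\Omega^{< q}_{-/\Q}[-1]$ if $B$ is a $\Q$-algebra. See \cite{EM} and
\cite{Bouis}.
\item[(M5)]
Let $B$ be a Henselian local ring of residue characteristic $p$. In degrees
$\le q$, the complex $\Z(q)(B)/p$ agrees with $\Z_p(q)^{\syn}(B)/p$, and
$\Z(q)(B)/\ell$ agrees with \'etale cohomology for primes $\ell \neq p$. See
\cite{EM} and \cite{Bouis}.
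\item[(M6)]
The functor $\Z_p(q)^{\syn}/p$ commutes with sifted colimits. It is built by
finitely many fiber sequences from shifts of the functors $L\Omega^j_{-/\Z}/p$.
Its relative term for a Henselian pair lies in degrees $\le q$. See
\cite[\S~5]{AMMN}.
\end{enumerate}

By (M4) and (M6), the relative motivic complex of a nilpotent ideal lies in
degrees $\le q$. In particular, $\Z(q)(B)$ lies in degrees $\le q$ if $B$ is a
local ring of one of the schemes $X_m$.

\subsection{Approximation by smooth schemes}\label{sec:Approx}
Let $Y$ be a regular affine $k_0$-scheme. An \emph{approximation} of $Y$ is a map
$Y \to X$ to a smooth affine $k_0$-scheme. A \emph{refinement} of it is a
factorization $Y \to X' \to X$ through another approximation. By Popescu's theorem
\cite{Popescu}, the approximations form a cofiltered category with limit $Y$.
Hence closed subsets of $Y \times \P^r$, and inclusions between constructible
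subsets, are defined over some approximation. Refining can destroy bounds on
codimension. The next lemma restores them.

\begin{lem}\label{lem:Codim}
Let $Y \to X$ be an approximation. Let $W_i \subset X \times \A^{r_i}$ be finitely
many closed subsets whose inverse images in $Y \times \A^{r_i}$ have codimension
$\ge q$. Then there is a refinement $X'$ such that their inverse images in
$X' \times \A^{r_i}$ have codimension $\ge q$. We can choose $X'$ to be
equidimensional with $\Omega^1_{X'}$ free.
\end{lem}
\begin{proof}
The closure $\ov{W}_i \subset Y \times \P^{r_i}$ of the inverse image of $W_i$ has
codimension $\ge q$. After refining $X$ and pulling back the $W_i$, we can assume
that $\ov{W}_i$ is the inverse image of a closed subset
$V_i \subset X \times \P^{r_i}$ which contains $W_i$.

Write $g \colon \wt{Y} \to \wt{X}$ for the map
$Y \times \P^{r_i} \to X \times \P^{r_i}$. Let $V$ be an irreducible component of
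$V_i$ of codimension $c$, and suppose that $g^{-1}(V)$ is not empty. Let $y$ be a
generic point of $g^{-1}(V)$. The local ring of $\wt{Y} \times V$ at the point of
the graph of $g$ over $y$ has dimension $\dim(\sO_{\wt{Y},y}) + \dim(V)$. Since
$\wt{X}$ is smooth, the graph is locally defined by $\dim(V) + c$ equations. These
cut our local ring down to dimension zero. It follows that
$c \ge \dim(\sO_{\wt{Y},y}) \ge q$.

Therefore, the components of the $V_i$ of codimension $< q$ project onto a closed
subset of $X$ which misses the image of $Y$. Let $h_1, \ldots , h_s$ be equations
for this subset. They generate the unit ideal on $Y$. So $Y \to X$ lifts to
$X'' = \{\sum h_j v_j = 1\} \subset X \times \A^s$. The scheme $X''$ is affine and
is smooth over the complement of the subset, so the bounds hold on $X''$. We
finally let $X'$ be the total space of a vector bundle on $X''$ whose sum with the
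tangent bundle is free of constant rank. We map $Y$ to $X'$ through the zero
section.
\end{proof}

\subsection{Construction of the cycle class map}\label{sec:CCM}
We fix $q \ge 0$. We choose a presheaf of cochain complexes $\sE$ on smooth
$k_0$-schemes whose sections compute $\Z(q)[2q]$. For an open subscheme $U$ of a
regular affine $k_0$-scheme, we let $\sE(U)$ be the colimit of the complexes
$\sE(X)$ over all maps from $U$ to smooth schemes $X$. This colimit is filtered,
so $\sE(U)$ computes $\Z(q)(U)[2q]$ by (M1). It is strictly functorial in $U$. For
a closed subset $W \subset Y$, we let $\sE_W(Y)$ be the mapping fiber of
$\sE(Y) \to \sE(Y \setminus W)$.

\begin{lem}\label{lem:Purity}
Let $Y$ be a regular affine $k_0$-scheme and let $W \subset Y$ be closed of
codimension $\ge q$. Then $\sE_W(Y)$ has cohomology only in degree zero, and
$H^0(\sE_W(Y)) \cong Z^q_W(Y)$. This isomorphism commutes with the pull-back maps
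of \S~\ref{sec:Notn}.
\end{lem}
\begin{proof}
For smooth $Y$, this is standard, since motivic cohomology with support in $W$ is
given by the higher Chow groups of $W$. In general, Lemma~\ref{lem:Codim} writes
$\sE_W(Y)$ as a filtered colimit of complexes $\sE_{W_X}(X)$, where $X$ is smooth,
$W_X$ has codimension $\ge q$ and its inverse image is $W$. This proves the first
assertion. The pull-back of cycles from the schemes $X$ then defines a natural map
$H^0(\sE_W(Y)) \to Z^q_W(Y)$.

The same argument shows that $\sE_{W'}(Y)$ is acyclic if $W'$ has codimension
$\ge q+1$. To prove that our map is bijective, we can therefore semi-localize $Y$
at the points of $W$ of codimension $q$. Then $W$ is a finite set of closed points,
defined by $q$ functions which are regular parameters at each of them. On an
approximation $X$ carrying these functions, their zero scheme $W_X$ is smooth of
codimension $q$ near the image of $Y$. Our map is thus the isomorphism
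$\varinjlim H^0(W_X, \Z) \to H^0(W,\Z)$.
\end{proof}

Let $Y^\bullet$ be a cosimplicial regular affine $k_0$-scheme. Suppose that we are
given a family $\sS$ of closed subsets of codimension $\ge q$ of the schemes $Y^n$.
Assume that it is stable under finite unions, closed subsets and inverse images by
the structure maps. Let $z^q_{\sS}(Y^\bullet)$ be the complex of cycles with support
in $\sS$. We set $\sE(Y^n \setminus \sS) = \varinjlim_{W \in \sS} \sE(Y^n \setminus W)$.
Lemma~\ref{lem:Purity} gives a distinguished triangle
\begin{equation}\label{eqn:Triangle}
z^q_{\sS}(Y^\bullet) \xrightarrow{cyc} |\sE(Y^\bullet)| \to
|\sE(Y^\bullet \setminus \sS)|.
\end{equation}

We call a closed subset of $Y^n$ \emph{good} if its inverse image under every
structure map $Y^r \to Y^n$ has codimension $\ge q$. If the degeneracy maps are
flat, it is enough to test the faces. We write $z^q(Y^\bullet)$ for the complex
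attached to the family of all good subsets. The resulting map $cyc$ is natural for
level-wise flat maps of cosimplicial schemes. For $Y^\bullet = X \times \Delta^\bullet$,
we get Bloch's complex $z^q(X, \bullet)$.

\begin{thm}[Levine]\label{thm:Levine}
If $X$ is smooth and affine over $k_0$, then
$cyc \colon z^q(X, \bullet) \to |\sE(X \times \Delta^\bullet)|$ is a
quasi-isomorphism.
\end{thm}

Indeed, this is the map from the $q$-th stage of the homotopy coniveau tower of
$\Z(q)[2q]$. That stage is the $q$-effective cover by
\cite[Theorems~7.1.1 and 9.0.3]{Levine-HC}, and $\Z(q)$ is already $q$-effective.

\section{A moving lemma for Noetherian test schemes}\label{sec:Moving}
The moving lemma of Chow, Bloch and Levine (see
\cite[Part~I, Chapter~II, \S~3.5]{Levine-MM}) puts cycles in good position with
respect to finitely many subvarieties. This does not suffice for a map from an
affinoid, whose image may be Zariski dense in a variety of larger dimension. We
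prove a variant which allows such maps. It follows Chow's method of residual
cycles, but we let the projection depend on the point, so that one step is enough.

In this section, $X$ is a smooth affine $k_0$-scheme of pure dimension $d$ such that
$\Omega^1_X$ is free.

\subsection{Test families}\label{sec:Test}
We say that a map $T \to \Delta^m$ is \emph{flat over a face} if it factors through
a flat map to a face of $\Delta^m$.

\begin{defn}\label{defn:Test}
A \emph{test family} $\sT$ consists, for each $m \ge 0$, of a collection $\sT_m$ of
maps $T \to X \times \Delta^m$, where $T$ is Noetherian and $T \to \Delta^m$ is flat
over a face. We require the following.
\begin{enumerate}
\item
$\sT_m$ contains the identity map.
\item
$\sT$ is stable under composition with the structure maps of
$X \times \Delta^\bullet$.
\item
$\sT_m$ has a finite subset such that every member of $\sT_m$ is a flat map followed
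by a member of this subset.
\end{enumerate}
A closed subset of $X \times \Delta^m$ is \emph{$\sT$-good} if its inverse image under
every member of $\sT_m$ has codimension $\ge q$.
\end{defn}

The cycles with $\sT$-good support form a subcomplex
$z^q_{\sT}(X, \bullet) \subset z^q(X, \bullet)$.

\begin{prop}\label{prop:Moving}
The inclusion $z^q_{\sT}(X, \bullet) \subset z^q(X, \bullet)$ is a quasi-isomorphism.
\end{prop}

For a finitely generated extension $L$ of $k_0$, the schemes $T_L$ are Noetherian and
form a test family for $X_L$. We write $Q(L)$ for the quotient complex
$z^q(X_L, \bullet)/z^q_{\sT}(X_L, \bullet)$. We have to show that $Q(k_0)$ is acyclic.

\begin{lem}\label{lem:Specialize}
If $L$ is purely transcendental over $k_0$, then $Q(k_0) \to Q(L)$ is injective on
homology.
\end{lem}
\begin{proof}
It is enough to treat an extension $L \subset L(\lambda)$. Let $Z \in z^q(X_L,m)$ and
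suppose that $Z_{L(\lambda)} = \partial V + V'$, where $V'$ has $\sT$-good support. We
take the closures of the supports of $V$ and $V'$ over $\A^1_L = \Spec(L[\lambda])$.

Let $T$ be one of the finitely many tests for $V'$, or a face for $V$. The inverse
image of the relevant closure in $T_L \times \A^1$ has finitely many irreducible
components. Those which dominate $\A^1_L$ have codimension $\ge q$. The others lie
over finitely many closed points of $\A^1_L$. Let $c$ be any other closed point. A
point of the inverse image lying over $c$ is a proper specialization of a point of
codimension $\ge q$. So it has codimension $\ge q+1$ in $T_L \times \A^1$, and
codimension $\ge q$ in the fiber over $c$.

It follows that for all but finitely many $c$, our identity specializes to
$Z_{L(c)} = \partial V_c + V'_c$, with $V_c \in z^q(X_{L(c)}, m+1)$ and
$V'_c \in z^q_{\sT}(X_{L(c)}, m)$. Pushing forward to $X_L$ shows that $[L(c):L] Z$ is
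a boundary in $Q(L)$. The degrees of these points $c$ have no common factor, so $Z$
is a boundary.
\end{proof}

\subsection{Moving the diagonal}\label{sec:Diagonal}
We write a point of $X \times \A^1 \times P \times X$ as $(x,u,a,y)$.

\begin{lem}\label{lem:Gamma}
There are an affine space $P$ over $k_0$ and a closed subscheme
$\Gamma \subset X \times \A^1 \times P \times X$ with the following properties. Here
$\Gamma^\circ$ is the complement in $\Gamma$ of $\{u = 0, \ x = y\}$.
\begin{enumerate}
\item
The map $(x,u,a) \colon \Gamma \to X \times \A^1 \times P$ is finite and flat.
\item
The map $(x,u,y) \colon \Gamma^\circ \to X \times \A^1 \times X$ is smooth.
\item
The fiber of $\Gamma$ over $u = 0$ is the disjoint union of $\{x = y\}$, with its
reduced structure, and a subscheme $\Gamma'_0 \subset \Gamma^\circ$.
\item
The map $(u,y) \colon \Gamma \to \A^1 \times X$ is smooth.
\end{enumerate}
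\end{lem}
\begin{proof}
We embed $X$ in $\A^N$. The part at infinity $X_\infty$ of its closure in $\P^N$ has
dimension $< d$. By prime avoidance, there are homogeneous forms $G_1, \ldots , G_d$ in
$N$ variables, of degrees at least three, without common zero on $X_\infty$. Since
$\Omega^1_X$ is free, there are functions $c_{ij}$ on $X$ such that the forms
$\sum_j c_{ij} dx_j$, for $1 \le i \le d$, are a basis of it. We let $P$ have
coordinates $a_{ij}$, where $1 \le i \le d$ and $0 \le j \le N$. We define $\Gamma$ by
the $d$ equations
\begin{equation}\label{eqn:Gamma}
G_i(y-x) + \sum_{j=1}^N a_{ij}(y_j - x_j)^2 + \sum_{j=1}^N c_{ij}(x)(y_j - x_j)
= a_{i0} u.
\end{equation}

The leading form in $y$ of the $i$-th equation is $G_i(y)$. So the closure of $\Gamma$
has no points with $y \in X_\infty$. Thus the map in (1) is proper and affine, hence
finite. It is flat because $\Gamma$ is cut out by $d$ equations in a smooth scheme of
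relative dimension $d$.

The $i$-th equation is affine linear in $a_{i0}, \ldots , a_{iN}$. Its coefficients
$u$ and $(y_j - x_j)^2$ vanish simultaneously only where $u = 0$ and $x = y$. This
proves (2). For $u = 0$, the equations vanish on the diagonal of $X \times X$ and give
a basis of its conormal sheaf. This proves (3). It also shows that their Jacobian with
respect to $x$ is invertible along $\Gamma \setminus \Gamma^\circ$. Together with (2),
this proves (4).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Moving}}\label{sec:Moving-proof}
Let $L$ be the function field of $P$ and let $Z \in z^q(X,m)$. We pull $Z$ back to
$\Gamma \times \Delta^m$ along $y$, push it forward along $(x,u,a)$ and restrict to
the generic point of $P$. This gives a cycle $H(Z)$ on
$X_L \times \A^1 \times \Delta^m$. The operation $H$ commutes with the restriction to
faces of $\Delta^m$. Let $H_0(Z)$ and $H_1(Z)$ be the cycles obtained in the same way
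from $\Gamma'_0$ and from the fiber of $\Gamma$ over $u = 1$. By
Lemma~\ref{lem:Gamma}, we have
\begin{equation}\label{eqn:Ends}
H(Z)|_{u=0} = Z_L + H_0(Z) \quad \mbox{and} \quad H(Z)|_{u=1} = H_1(Z).
\end{equation}

Consider any map $T \to X \times \A^1 \times \Delta^m$ from a Noetherian scheme which
is flat over a face $\Lambda$ of $\Delta^m$. We set
$\Gamma_T = T \times_{X \times \A^1} \Gamma$ and define $\Gamma^\circ_T$ likewise. The
composite
\[
\Gamma^\circ_T \to T \times X \to \Lambda \times X,
\]
in which the map to $X$ is $y$, is flat by Lemma~\ref{lem:Gamma}(2). So the inverse
image of $|Z|$ in $\Gamma^\circ_T$ has codimension $\ge q$. The same then holds for its
image under the finite flat map $\Gamma_T \to T \times P$. On
$\Gamma_T \setminus \Gamma^\circ_T$, we have $y = x$. We draw two conclusions.
\begin{enumerate}
\item[(a)]
$H_0(Z)$ and $H_1(Z)$ have $\sT$-good support for every $Z \in z^q(X,m)$.
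\item[(b)]
If the inverse image of $|Z|$ under $T \to X \times \Delta^m$ has codimension $\ge q$,
then so does the inverse image of $|H(Z)|$ in $T_L$.
\end{enumerate}

For $0 \le j \le m$, let $\theta_j \colon \Delta^{m+1} \to \A^1 \times \Delta^m$ be the
linear isomorphism which sends the vertex $v_i$ to $(0,v_i)$ if $i \le j$ and to
$(1,v_{i-1})$ if $i > j$. Its second component is a degeneracy map. We set
$h(Z) = \sum_j (-1)^j \theta_j^* H(Z)$. Applying (b) to the faces of
$X \times \Delta^{m+1}$ shows that $h(Z) \in z^q(X_L, m+1)$. Applying it to the members
of $\sT_{m+1}$, and using Definition~\ref{defn:Test}(2), shows that $h$ carries
$z^q_{\sT}(X,m)$ into $z^q_{\sT}(X_L,m+1)$.

The usual identity for the triangulation of a prism and \eqref{eqn:Ends} give
\[
\partial h(Z) + h(\partial Z) = H_1(Z) - H_0(Z) - Z_L.
\]
By (a), the map $Q(k_0) \to Q(L)$ is null-homotopic. We conclude by
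Lemma~\ref{lem:Specialize}. $\hfill\square$

\section{Cycle complexes vs motivic complexes}\label{sec:Comparison}
We can now prove the general comparison theorem and apply it to affinoid algebras.

\subsection{Proof of Theorem~\ref{thm:Main-2}}\label{sec:Proof-2}
Let $Y^\bullet$ be admissible and let
$\gamma \colon Y^\bullet \to Y^\bullet \times \Delta^\bullet$ be the graph of its map
to $\Delta^\bullet$. We consider two kinds of maps to $Y^n \times \Delta^m$:
\begin{equation}\label{eqn:Tests}
Y^r \times \Delta^s \to Y^n \times \Delta^m \quad \mbox{and} \quad
Y^r \xrightarrow{\gamma} Y^r \times \Delta^r \to Y^n \times \Delta^m,
\end{equation}
where the unmarked arrows are arbitrary products of structure maps. Let $\sS$ be the
family of closed subsets whose inverse images under all these maps have codimension
$\ge q$. It is stable under inverse images by products of structure maps. So
$C_{n,m} = \sE(Y^n \times \Delta^m \setminus \sS)$ is a bisimplicial complex. For
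$m = 0$, the members of $\sS$ are the good subsets of $Y^n$. By \eqref{eqn:Triangle},
we must show that $|C_{\bullet, 0}|$ is acyclic.

The inverse image under $\gamma$ of a member of $\sS$ is good. Hence the projection and
$\gamma$ induce simplicial maps $C_{n,0} \to C_{n,n} \to C_{n,0}$ whose composite is
the identity. By the Eilenberg-Zilber theorem, it is enough to show that
$|C_{n, \bullet}|$ is acyclic for each $n$.

We fix $n$ and let $c$ be a cocycle of $|C_{n,\bullet}|$. It has finitely many nonzero
components $c_m \in \sE(Y^n \times \Delta^m \setminus W_m)$, with $W_m \in \sS$. After
enlarging the $W_m$ in descending order of $m$, we can assume that the faces of $W_m$
lie in $W_{m-1}$, and that the cocycle equations hold in the complexes
$\sE(Y^n \times \Delta^m \setminus W_m)$. These finitely many subsets, inclusions,
cochains and equations descend to an approximation $Y^n \to X$. By
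Lemma~\ref{lem:Codim}, applied to all faces of the descended subsets
$W_{m,X} \subset X \times \Delta^m$, we can refine $X$ so that each $W_{m,X}$ meets the
faces in codimension $\ge q$ and $X$ is as in \S~\ref{sec:Moving}.

Let $\sT_m$ consist of the structure maps $X \times \Delta^s \to X \times \Delta^m$ and
of the composites of the maps \eqref{eqn:Tests} with
$Y^n \times \Delta^m \to X \times \Delta^m$. Each of them is flat over a face, because
$Y^r \to \Delta^r$ is flat. Conditions (1) and (2) of Definition~\ref{defn:Test} are
clear. For (3), we factor an order preserving map to $[n]$, $[m]$ or $[n] \times [m]$
as a surjection of finite ordinals followed by an injection. There are finitely many
injections, and the surjections induce flat maps. So $\sT$ is a test family.

The subsets $W_{m,X}$ are $\sT$-good, and the inverse image in $Y^n \times \Delta^m$ of
any $\sT$-good subset lies in $\sS$. Writing $\sT$ also for the family of $\sT$-good
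subsets, we see that $c$ is the image of a cocycle under the pull-back map
\[
|\sE(X \times \Delta^\bullet \setminus \sT)| \to |C_{n, \bullet}|.
\]
The source is acyclic by \eqref{eqn:Triangle}, Proposition~\ref{prop:Moving} and
Theorem~\ref{thm:Levine}. Hence $c$ is a coboundary. $\hfill\square$

\subsection{The spectral sequence}\label{sec:SS}
Let $A$ be a regular affinoid $F$-algebra of dimension $d$. The ring
$A\langle \Delta^n \rangle_m \cong A\langle x_1, \ldots , x_n \rangle$ is regular of
dimension $d+n$, and it is flat over $A[x_1, \ldots , x_n]$. Each degeneracy map has the
form $B \to B\langle x \rangle$ and is flat. So the coordinates $t_i = x_i/\pi^m$ make
$\Spec(A\langle \Delta^\bullet \rangle_m)$ admissible. Theorem~\ref{thm:Main-2} yields
\begin{equation}\label{eqn:Analytic}
z^q(A, \bullet; m) \xrightarrow{\simeq} |\Z(q)(A\langle \Delta^\bullet \rangle_m)|[2q].
\end{equation}
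This is natural for flat maps in $A$. It is also compatible with the transition maps
$x_i \mapsto \pi x_i$, which are flat since they are restrictions to affinoid
subdomains.

\begin{proof}[Proof of Theorem~\ref{thm:Main-0}, except part (3)]
We filter $|K(A\langle \Delta^\bullet \rangle_m)|$ by the spectra
$|\Fil^q K(A\langle \Delta^\bullet \rangle_m)|$. The graded pieces are the complexes
$z^q(A, \bullet;m)$ by \eqref{eqn:Analytic}. By (M1), the spectrum
$\Fil^q K(A\langle \Delta^n \rangle_m)$ is $(q-d-n)$-connective. The filtration by
skeleta then shows that its realization is $(q-d)$-connective. So we obtain a strongly
convergent spectral sequence, and (1) holds by naturality. The rational splitting in
(M1) is natural and passes to the realization. This gives (2).
\end{proof}

Since $z^q(A,n;m) = 0$ for $q > d+n$, the spectral sequence has an edge map
$\CH^{d+n}(A,n;m) \to K_n(A;m)$ with torsion kernel. It is the analytic counterpart of
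the cycle class map for 0-cycles in \cite{GK-0}.

\section{The infinitesimal thickenings}\label{sec:Thick}
From now on, $F$ is discretely valued. We shall compare the right hand side of
\eqref{eqn:Analytic} with the cohomology of the thickenings. The use of integral models
of the simplices for this purpose is taken from \cite{KST}.

\subsection{Two simplicial rings}\label{sec:Resolution}
Let $\sA$ be a flat $O$-algebra which is topologically of finite type. For $m \ge 1$,
we set
\[
P^m_n = \frac{\sA\langle x_0, \ldots , x_n \rangle}{(\sum x_i - \pi^m)}
\cong \sA\langle x_1, \ldots , x_n \rangle, \qquad
Q^m_n = \frac{\sA[[x_0, \ldots , x_n]]}{(\sum x_i - \pi^m)}
\cong \sA[[x_1, \ldots , x_n]].
\]
Both simplicial rings are augmented to $\sA/\pi^m$ by $x_i \mapsto 0$. The inclusions
and the substitution $x_i \mapsto \pi x_i$ define maps
\begin{equation}\label{eqn:Interleave}
P^{m+1}_\bullet \to Q^{m+1}_\bullet \to P^m_\bullet \to Q^m_\bullet
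\end{equation}
which are compatible with the augmentations.

\begin{lem}\label{lem:Resolution}
The map $Q^m_\bullet \to \sA/\pi^m$ is a weak equivalence, and each $Q^m_n$ is Henselian
along the kernel of the augmentation.
\end{lem}
\begin{proof}
The linear forms in $x_0, \ldots , x_n$ make up a simplicial $\sA$-module whose
normalized complex is $\sA \xrightarrow{\cong} \sA$. So it is contractible, and so are
its symmetric powers of positive degree. Taking the product over all degrees, we see
that $\sA[[x_0, \ldots , x_\bullet]] \to \sA$ is a weak equivalence. It sends the
non-zero divisor $\sum x_i - \pi^m$ to the non-zero divisor $-\pi^m$. This gives the
first assertion. The second holds because $Q^m_n$ is complete along the kernel.
\end{proof}

The next lemma is the mechanism behind \cite[Appendix~A]{EHKSY}.

\begin{lem}\label{lem:Kan}
Let $Q_\bullet \to B$ be a weak equivalence from a simplicial ring to a ring, such that
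each $Q_n$ is Henselian along the kernel. Let $\sF$ be a functor from rings to spectra
or complexes which is left Kan extended from smooth $\Z$-algebras. Then
$|\sF(Q_\bullet)| \simeq \sF(B)$.
\end{lem}
\begin{proof}
The map $Q_\bullet \to B$ is a trivial Kan fibration. So $Q_n$ surjects onto its
matching ring relative to $B$. The kernel lies in a Henselian ideal and is therefore
Henselian. Points of a smooth affine scheme $X$ lift along such surjections. Hence
$X(Q_\bullet) \to X(B)$ is a trivial Kan fibration. The lemma follows since $\sF$ is a
colimit of functors of the form $X(-)_+ \otimes M$.
\end{proof}

Let $\sF$ be any functor with $|\sF(Q^m_\bullet)| \simeq \sF(\sA/\pi^m)$ for all $m$.
It follows from \eqref{eqn:Interleave} that the kernel and the cokernel of
\begin{equation}\label{eqn:Theta}
\pi_n|\sF(P^m_\bullet)| \to \pi_n \sF(\sA/\pi^m)
\end{equation}
are killed by one transition map.

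\subsection{End of the proof of Theorem~\ref{thm:Main-0}}\label{sec:Proof-0}
Let $\sA$ be regular and $A = \sA[1/\pi]$. Then $P^m_n$ is regular and
$P^m_n[1/\pi] = A\langle \Delta^n \rangle_m$. The fiber of $K(P^m_n) \to K(P^m_n[1/\pi])$
is the $G$-theory of the polynomial ring $(\sA/\pi)[x_1, \ldots , x_n]$. By the homotopy
invariance of $G$-theory, the square
\[
\xymatrix@C1.5pc@R1.3pc{
K(\sA) \ar[r] \ar[d] & K(A) \ar[d] \\
|K(P^m_\bullet)| \ar[r] & |K(A\langle \Delta^\bullet \rangle_m)|}
\]
is cocartesian. By (M3) and Lemmas~\ref{lem:Resolution} and \ref{lem:Kan}, the remark on
\eqref{eqn:Theta} applies to connective $K$-theory. So the lower left corner has the same
pro-homotopy groups as $\{K_{\ge 0}(\sA/\pi^m)\}_m$. Replacing $K_{\ge 0}(\sA/\pi^m)$ by
$K(\sA/\pi^m)$ changes the push-out only in negative degrees. This proves (3).
$\hfill\square$

\subsection{Proof of Theorem~\ref{thm:Main-1}}\label{sec:Proof-1}
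Let $\Spf(\sA) \subset \fX$ be an affine open. The rings $\sA$, $P^m_n$ and $Q^m_n$ are
flat over $O$. Their fibers are geometrically regular, because these rings keep their
shape under finite extensions of $F$ and of $k$. By \cite{Popescu}, they are filtered
colimits of smooth $O$-algebras. By (M2) and the homotopy invariance of $\Z(q-1)$ on
smooth $k$-schemes, the square
\begin{equation}\label{eqn:Square}
\xymatrix@C1.5pc@R1.3pc{
\Z(q)(\sA) \ar[r] \ar[d] & \Z(q)(\sA[1/\pi]) \ar[d] \\
|\Z(q)(P^m_\bullet)| \ar[r] & |\Z(q)(P^m_\bullet[1/\pi])|}
\end{equation}
is cocartesian. By \eqref{eqn:Analytic}, the lower right corner sheafifies to
$\Z(q)^{\an}_m$. Let $\sM_m$ be the sheafification of the push-out of
\[
\Z(q)(\sA/\pi^m) \leftarrow \Z(q)(\sA) \to \Z(q)(\sA[1/\pi]).
\]
By (M2), there are compatible fiber sequences
\begin{equation}\label{eqn:M}
\Z(q)_{X_m} \to \sM_m \to \Z(q-1)_{X_1}[-1].
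\end{equation}
The augmentation of $P^m_\bullet$ and \eqref{eqn:Square} define a map
$\Z(q)^{\an}_m \to \sM_m$. Its cone is the sheafified cone of
$|\Z(q)(P^m_\bullet)| \to \Z(q)(\sA/\pi^m)$.

Let $y$ be a point of $X_1$. Let $Q^m_{\bullet,y}$ be the colimit of the simplicial rings
$Q^m_\bullet$ over the affine neighborhoods of $y$. By Lemma~\ref{lem:Resolution}, it is
a resolution of $\sO_{X_m,y}$ by rings which are Henselian along the kernel. In
particular, these rings are local. The complex $\Z(q)$ lies in degrees $\le q$ on them by
(M2), and on $\sO_{X_m,y}$ by the remark after (M6). So (M3) and Lemma~\ref{lem:Kan} give
\begin{equation}\label{eqn:Stalk}
|\Z(q)(Q^m_{\bullet,y})| \xrightarrow{\simeq} \Z(q)(\sO_{X_m,y}).
\end{equation}

We now argue as for \eqref{eqn:Theta}. We find that the cohomology of the stalk at $y$ of
the cone of $\Z(q)^{\an}_m \to \sM_m$ is killed by two transition maps. This bound does
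not depend on $y$, so the cohomology sheaves of the cones form zero pro-sheaves. As $X_1$
has finite cohomological dimension, we obtain
\begin{equation}\label{eqn:Pro-iso}
\{H^i(\fX, \Z(q)^{\an}_m)\}_m \xrightarrow{\cong} \{H^i(\fX, \sM_m)\}_m.
\end{equation}
The theorem follows from \eqref{eqn:M}. $\hfill\square$

\section{The case of fields}\label{sec:Fields}
In this last section, we take $\fX = \Spf(O)$ and write $O_m = O/\pi^m$. The sheaf $\sM_m$
is now a complex $M_m$, and \eqref{eqn:Pro-iso} reads
$\{\CH^q(F,n;m)\}_m \cong \{H^{2q-n}(M_m)\}_m$.

Suppose that $k$ is finite and $q \ge 1$. Then $\Z(q)(k) \simeq K_{2q-1}(k)[-1]$. The
cohomology of $\Z_p(q)^{\syn}(O_m)$ is finite and lies in degrees one and two, and it
vanishes for $m = 1$ (see \cite{AKN}). By (M4), the groups $H^i(O_m, \Z(q))$ are finite and
vanish unless $i \in \{1,2\}$. By (M1), we get for $q \ge 2$
\begin{equation}\label{eqn:Chain}
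H^1(O_m, \Z(q)) \cong K_{2q-1}(O_m) \quad \mbox{and} \quad
H^2(O_m, \Z(q)) \cong K_{2q-2}(O_m).
\end{equation}

\subsection{Proof of Corollary~\ref{cor:Fields}(1)}\label{sec:p-adic}
Let $D_m$ be the fiber of $\Z(q)(O) \to \Z(q)(O_m)$. It is also the fiber of
$\Z(q)(F) \to M_m$. We claim that the cohomology of $\{D_m/N\}_m$ is pro-zero for every
$N$. We can assume that $N$ is prime. If $N \neq p$, this follows from (M5) and the
invariance of \'etale cohomology for Henselian pairs.

By (M5) and the last part of (M6), the complex $D_m/p$ is the relative term of
$\Z_p(q)^{\syn}/p$. By (M6) again, it is enough to see that
$L\Omega^j_{O/\Z}/p \to \{L\Omega^j_{O_m/\Z}/p\}_m$ is a pro-isomorphism on cohomology. This
holds because $\{L_{O_m/O}\}_m$ is pro-zero and $O/p \to \{O/p \otimes^L_O O_m\}_m$ is a
pro-isomorphism. The claim follows.

The cohomology groups of $M_m$ are finite by \eqref{eqn:M}, since $q \ge 2$. We therefore
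get
\[
\{H^i(M_m)\}_m \cong \{H^i(M_m/N)\}_{m,N} \cong \{H^i(F, \Z/N(q))\}_N.
\]
The field $F$ has cohomological dimension $2 \le q$. So the last pro-group is
$\{H^i(F, \mu_N^{\otimes q})\}_N$ by the Beilinson-Lichtenbaum theorem \cite{Voev-BK}.
$\hfill\square$

\subsection{Proof of Corollary~\ref{cor:Fields}(2)}\label{sec:Laurent}
The residue map in \eqref{eqn:M} is split on cohomology by multiplying classes of $k$ with
the symbol $\{t\}$. The projection $O_m = k[t]/(t^m) \to k$ is split too. Let $R_m$ be the
fiber of $\Z(q)(O_m) \to \Z(q)(k)$. It remains to compute $\{H^i(R_m)\}_m$.

We know that $H^i(R_m) = 0$ for $i > q$. By the Nesterenko-Suslin theorem of \cite{EM}, the
group $H^q(R_m)$ is the relative improved Milnor $K$-group of $O_m$. So
$\{H^q(R_m)\}_m \cong \{\W_m\Omega^{q-1}_k\}_m$ by \cite[Corollary~4.6]{GK}. The vanishing
for $i < q$ is a motivic form of a theorem of Morrow \cite{Morrow}, and we indicate a direct
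proof.

On smooth $\F_p$-algebras, let $B^j \subset Z^j \subset \phi_*\Omega^j$ be the modules of
exact and closed forms, where $\phi$ is the Frobenius. Let $\sG$ be one of $\Omega^j$,
$\phi_*\Omega^j$, $Z^j$, $B^j$ and $\phi_*\Omega^j/B^j$, and let $L\sG$ be its left Kan
extension. We claim that
\begin{equation}\label{eqn:Discrete}
\{\sG(k[t]) \otimes^L_{k[t]} O_m\}_m \to \{L\sG(O_m)\}_m
\end{equation}
is a pro-isomorphism on cohomology. For the first two functors, this holds because
$\{L_{O_m/k[t]}\}_m$ is pro-zero. For the others, it follows by induction on $j$ from
$B^0 = 0$, from $\phi_*\Omega^j/Z^j \cong B^{j+1}$ and from the Cartier isomorphism
$Z^j/B^j \cong \Omega^j$.

The source of \eqref{eqn:Discrete} lies in degree zero, since $\sG(k[t])$ is flat. The
complex $\Z_p(q)^{\syn}[q]/p$ is the fiber of
$1 - C^{-1} \colon L\Omega^q \to L(\Omega^q/B^q)$. By (M4), we get $\{H^i(R_m)/p\}_m = 0$ for
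$i < q$, and hence $\{H^i(R_m)/p^r\}_m = 0$ for all $r$. By (M4) again, each $H^i(R_m)$ is
derived $p$-complete and $p$-power torsion. So it has finite exponent by \cite{Bhatt-T}. It
follows that $\{H^i(R_m)\}_m = 0$ for $i < q$. $\hfill\square$

\subsection{Cycles of a single radius}\label{sec:Single}
We take $\sA = O$ in \S~\ref{sec:Resolution}. The simplicial ring
\[
S_\bullet = Q^m_\bullet/\pi = k[[x_0, \ldots , x_\bullet]]/(x_0 + \cdots + x_\bullet)
\]
does not depend on $m$. It is the completion of the degenerate simplex of \cite{BE}.

\begin{lem}\label{lem:Degenerate}
If $k$ is a finite field and $j \ge 1$, then
$|\Z(j)(S_\bullet)| \simeq \Z(j)(k) \oplus \W_j(k)$, with $\W_j(k)$ in degree zero.
\end{lem}
\begin{proof}
Let $N$ be the fiber of the split map $|\Z(j)(S_\bullet)| \to \Z(j)(k)$. Let $\fm_\bullet$ be
the kernel of $S_\bullet \to k$. If $X$ is smooth over $\F_p$, then \'etale coordinates
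identify each fiber of $X(S_\bullet) \to X(k)$ with a power of $\fm_\bullet$. This is a
connected simplicial $\F_p$-vector space, so it is acyclic with $\Z[1/p]$-coefficients. The
rings $S_n$ and $k$ are filtered colimits of smooth $\F_p$-algebras. Arguing as in
Lemma~\ref{lem:Kan}, we get $N[1/p] = 0$. It is therefore enough to show that the
$p$-completion of $N$ is $\W_j(k)$.

By the proof of Lemma~\ref{lem:Resolution}, the simplicial ring $S_\bullet$ represents
$k \otimes^L_{k[z]} k$. By (M5) and (M6), the $p$-completion of $N$ is the reduced syntomic
complex of this ring. We compute it using the lift $W \otimes^L_{W[z]} W$, where $W = W(k)$,
and the Frobenius lift $z \mapsto z^p$. It is the fiber of ${\rm can} - \phi/p^j$ from the
$j$-th step $\sN^j$ of the Nygaard filtration to the $p$-completed derived de Rham complex
of the lift. The Nygaard filtration is the product of the $p$-adic and the Hodge filtrations
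(see \cite[\S~8.1]{BMS}).

The derived de Rham complex of $W$ over $W[z]$ is, up to $p$-completion, the divided power
algebra $\bigoplus_w W z^w/w!$, and the Hodge filtration is the divided power filtration
(see \cite{Bhatt-dR}). By base change, our complex is the cone of multiplication by $z$ on
it. Its reduced part is the $p$-completed sum of the pieces of weight $w \ge 1$. The piece of
weight $w$ is $W/w$, generated by $z^w/w!$. The piece of $\sN^j$ of weight $w$ is
\[
\sN^j_w = \begin{cases}
W/pw, \ \mbox{generated by } p^{j-w}z^w/w!, & \mbox{if } w \le j, \\
W/w, \ \mbox{generated by } z^w/w!, & \mbox{if } w > j.
\end{cases}
\]
The integer $(pw)!/w!$ has $p$-adic valuation $w$. So $\phi/p^j$ maps $\sN^j_w$ bijectively
onto the piece of weight $pw$ if $w \le j$, and it is divisible by $p$ if $w > j$.

It follows that ${\rm can} - \phi/p^j$ is an equivalence on the part of weight $> j$, and we
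can divide by this part. What remains is a sum over the integers $e \le j$ prime to $p$. Let
$s = s(e)$ be defined by $p^{s-1}e \le j < p^se$. The corresponding summand is a map
\[
W/p \oplus \cdots \oplus W/p^s \to W/p \oplus \cdots \oplus W/p^{s-1}.
\]
Its restriction to the first $s-1$ terms is triangular with bijective diagonal entries. So
it is surjective, with kernel isomorphic to $W/p^s$. Finally,
$\bigoplus_e W/p^{s(e)} \cong \W_j(k)$ by the $p$-typical decomposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Finite}]
The ring $Q^m_n = O[[x_1, \ldots , x_n]]$ is regular and is flat over
$O[x_1, \ldots , x_n]$. The degeneracy maps have the form $B \to B[[x]]$. So
$Y^\bullet = \Spec(Q^m_\bullet[1/\pi])$ is admissible. We realize the fiber sequences (M2)
of the rings $Q^m_n$. By \eqref{eqn:Stalk} and Theorem~\ref{thm:Main-2}, we get a fiber
sequence
\[
\Z(q)(O_m) \to z^q(Y^\bullet)[-2q] \to |\Z(q-1)(S_\bullet)|[-1].
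\]
By Lemma~\ref{lem:Degenerate}, the cohomology of the last term is $\W_{q-1}(k)$ in degree
one, $K_{2q-3}(k)$ in degree two, and zero elsewhere. The cohomology of the first term is
given by \eqref{eqn:Chain}. The long exact sequence proves the theorem.
\end{proof}

\end{document}
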